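\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\core{core}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\area{area}
\DeclareMathOperator\diam{diam}
\newcommand{\eps}{\epsilon}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\title[Asymptotically geodesic correspondences]{Asymptotically geodesic correspondences and the Ehrenpreis problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any two closed hyperbolic 3-manifolds $M$ and $N$ have finite covers that are $(1+\eps)$-bilipschitz outside a set whose $1/\eps$-neighborhood has relative volume at most $\eps$. We also show that some finite cover $M'$ of $M$ admits a map $f:M'\to N$ with $\vol M'\leq(1+\eps)\deg f\cdot\vol N$. Thus the Gromov--Thurston inequality is asymptotically sharp for every pair $M,N$. When $M$ and $N$ are incommensurable, the graphs of these maps equidistribute in $M\times N$.
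\end{abstract}

\maketitle

\section{Introduction}

A subset of a closed hyperbolic manifold is \emph{$\eps$-full} if the points within distance $1/\eps$ of its complement make up at most the fraction $\eps$ of the volume. Let $M$ and $N$ be closed oriented hyperbolic 3-manifolds. An \emph{asymptotically geodesic correspondence} from $M$ to $N$ is a sequence of orientation-preserving, locally $(1+\eps_n)$-bilipschitz maps $f_n:U_n\to N$, where $U_n$ is $\eps_n$-full in a finite cover of $M$ and $\eps_n\to0$. On large balls around most points, the graph of $f_n$ is close to a totally geodesic copy of $\bH^3$ in $M\times N$.

A closed totally geodesic graph exists only when $M$ and $N$ are commensurable. We show that asymptotically geodesic correspondences always exist. They can be chosen to match up finite covers of $M$ and $N$ (Theorem \ref{ehr}), or to extend continuously over the whole cover of $M$ (Theorem \ref{dom}).

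Two of our arguments draw on the work of Al Assal and Lowe on asymptotically geodesic surfaces \cite{AL}. They show that the limits of such surfaces obey Ratner's theorems, and yet that the surfaces can be steered, by cutting and regluing along good curves, in ways that totally geodesic surfaces cannot. An iteration of their surgery supplies the surfaces that close up our maps in Theorem \ref{dom}. A limiting argument like theirs, carried out in $M\times N$, gives Theorem \ref{equi}.

\subsection{Almost isometric finite covers}
The Ehrenpreis conjecture, proved by Kahn and Markovi\'c \cite{KME}, says that two closed hyperbolic surfaces have $(1+\eps)$-bilipschitz finite covers. In dimension three this is false for incommensurable manifolds, by Mostow rigidity. The problem is whether it becomes true once a negligible part of each cover is discarded. Asking only that this part have small volume would be vacuous, since one could use disjoint small balls. This is the reason for the definition of $\eps$-full.

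\begin{thm}\label{ehr}
Let $M$ and $N$ be closed oriented hyperbolic 3-manifolds and let $\eps>0$. There are connected finite covers $M'\to M$ and $N'\to N$, compact $\eps$-full submanifolds $U\subset M'$ and $U'\subset N'$, and an orientation-preserving $(1+\eps)$-bilipschitz homeomorphism $U\to U'$. The components of $U$ and $U'$ are $\pi_1$-injective handlebodies.
\end{thm}

Bilipschitz constants always refer to lengths of paths. A three-dimensional Ehrenpreis conjecture was proposed by Francaviglia, Frigerio and Martelli in their study of triangulations of finite covers \cite{FFM}. Several formulations are possible, and we do not claim that ours is equivalent to theirs.

\subsection{Maps of almost maximal degree}
A second way to pose the problem keeps the whole cover and gives up injectivity. Gromov and Thurston showed that every map $f:M'\to N$ of closed hyperbolic 3-manifolds satisfies
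\[
\vol M'\geq|\deg f|\cdot\vol N,
\]
with equality only if $f$ is homotopic to a covering \cite{T}. Sun proved that some finite cover $M'$ of $M$ maps to $N$ with nonzero degree \cite{Sun}, and Liu and Sun obtained degree one \cite{LS}. Derbez, Liu, Sun and Wang showed that the two sides of the inequality can be made to agree up to a factor depending on $M$ \cite{DLSW}. To our knowledge this was the best bound available. We show that the optimal factor is $1$.

\begin{thm}\label{dom}
Let $M$ and $N$ be closed oriented hyperbolic 3-manifolds and let $\eps>0$. There are a connected finite cover $M'\to M$ and a continuous map $f:M'\to N$ with
\[
\vol M'\leq(1+\eps)\deg f\cdot\vol N.
\]
Moreover, $f$ is orientation-preserving and locally $(1+\eps)$-bilipschitz on an $\eps$-full set.
\end{thm}

Our proofs give no bound on the degrees of the covers, and they leave the following open.

\begin{ques}
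Can the map in Theorem \ref{dom} be chosen to lift to a map of degree one onto a finite cover of $N$?
\end{ques}

\subsection{Closing up convex cores}
A \emph{convex cocompact cover} $E\to M$ is a covering with finitely many components, each noncompact and convex cocompact with nonelementary fundamental group. Write $C=\core E$ for its convex core and $\cN_r$ for the closed $r$-neighborhood. We measure the boundary of $C$ by
\[
b(E)=\vol(\cN_1C-C).
\]
Both theorems above come from closing up a convex core at a cost proportional to its boundary. From now on finite covers may be disconnected, and embeddings into covers of a space commute with the maps to that space.

\begin{thm}\label{embed}
There is $K=K(M)$ such that for every convex cocompact cover $E\to M$ there are $d\geq1$ and a finite cover $M'\to M$ containing a $d$-sheeted cover of $\cN_1C$, with
\[
\vol M'\leq d\,(\vol C+K\,b(E)).
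\]
\end{thm}

\begin{thm}\label{extend}
Let $T$ be a finite connected simplicial complex and let $L>0$. There is $K=K(M,T,L)$ with the following property. For every convex cocompact cover $E\to M$ and every $L$-Lipschitz map $f:C\to T$, there are $d\geq 1$ and a finite cover $M'\to M$ containing a $d$-sheeted cover $\hat C$ of $C$, such that $\vol M'\leq d\,(\vol C+K\,b(E))$ and the composition $\hat C\to C\to T$ extends continuously to $M'$.
\end{thm}

\subsection{Equidistribution}
Like asymptotically geodesic surfaces, our correspondences cannot avoid any open set, unless there is a closed totally geodesic one.

\begin{thm}\label{equi}
Suppose $M$ and $N$ have no common finite cover, and let $f_n:U_n\to N$ be any asymptotically geodesic correspondence. Then the images in $M\times N$ of the normalized volume measures of $U_n$ converge to the normalized product volume.
\end{thm}

\subsection{Related work and context}
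For surfaces, Kahn and Markovi\'c proved an Ehrenpreis theorem in the normalized Weil--Petersson metric for punctured surfaces \cite{KMW}, and Luo recently made the closed case effective \cite{Luo}. Han and Jiang have constructed asymptotically geodesic hypersurfaces in arithmetic hyperbolic manifolds \cite{HJ}.

Our almost isometric handlebodies come from Bowen's theorem on free groups in lattices \cite{B}. Without the volume bound, Theorem \ref{embed} is the subgroup separability theorem of Agol and Wise \cite{A,W}. For right-angled reflection groups, a bound of this type follows from the method of Scott \cite{Sc,ALR}. Lazarovich, Levit and Minsky proved a related quantitative statement for surfaces \cite{LLM}. Our proof follows the pattern of gluing along a hierarchy in \cite{HW2,A}, while keeping count of what is added. The use of nearly geodesic surfaces in place of discs to build maps is Sun's idea \cite{Sun}, and like him we rely on the work of Liu and Markovi\'c \cite{LM}.

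\subsection{Outline}
Section \ref{s:embed} proves Theorem \ref{embed}, and Section \ref{s:ehr} deduces Theorem \ref{ehr}. Section \ref{s:caps} constructs the surfaces that are used in Section \ref{s:extend} to prove Theorem \ref{extend}. Theorems \ref{dom} and \ref{equi} are proved in Sections \ref{s:dom} and \ref{s:equi}.

\section{Proof of Theorem \ref{embed}}\label{s:embed}

Write $G=\PSL_2\bC$, $M=\Gamma\backslash\bH^3$ and $N=\Lambda\backslash\bH^3$.

\subsection{Convex cores}
A convex cocompact cover $E$ has a compactification $\bar E=E\cup\partial E$, where $\partial E$ is the quotient of the domain of discontinuity $\Omega$. We give $\partial E$ the \emph{Thurston metric}, the infimum of the hyperbolic metrics of the round discs in $\Omega$.

We recall some facts from \cite{EM,KP}. The nearest point retraction $\partial E\to C$ is 1-Lipschitz. If $A$ is the area of $\partial C$ and $B$ is the length of its bending lamination, then $\area\partial E=A+B$ and
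\[
\vol(\cN_rC-C)=\int_0^r(A\cosh^2t+B\sinh t\cosh t)\,dt.
\]
It follows that
\begin{equation}\label{collar}
\area\partial E\asymp b(E)\qquad\text{and}\qquad\vol\cN_r(\partial C)\leq K(M,r)\,b(E).
\end{equation}
For the second bound, take a maximal 1-separated set in $\partial\cN_{1/2}C$. The open balls of radius $1/2$ about its points are disjoint, lie in $\cN_1C-C$, and have volume bounded below. The balls of radius $r+2$ cover $\cN_r(\partial C)$.

\subsection{Prescribing covers}
A hyperbolic fundamental group of a compact nonpositively curved cube complex is virtually special, and its quasiconvex subgroups are separable \cite{A,HW1}. The group $\Gamma$ is of this kind \cite{KM,BW}. We use a standard consequence of Wise's malnormal special quotient theorem.

\begin{lem}\label{command}
Let $B$ be a finite complex whose components have torsion-free, hyperbolic, virtually special fundamental groups. Let $A_1,\dots,A_k$ be connected $\pi_1$-injective subcomplexes, whose groups form a malnormal collection of quasiconvex subgroups in each component. Then there are finite covers $\dot A_i\to A_i$ with the following property. Given connected finite regular covers $A_i^\circ\to A_i$ factoring through $\dot A_i$, there is a cover $B^\circ\to B$ of constant finite degree in which every component of the preimage of $A_i$ is a copy of $A_i^\circ$.

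If $B$ is a closed hyperbolic 3-manifold and the subgroups have infinite index, then $B^\circ$ can be chosen connected, and with connected covers of every degree that are trivial over all these copies.
\end{lem}

\begin{proof}
Taking disjoint copies equalizes degrees, so assume $B$ is connected. For suitable $\dot A_i$, the quotient $Q$ of $\pi_1B$ by the normal closure of the $\pi_1A_i^\circ$ is hyperbolic and virtually special \cite{W,AGM}, and the finite groups $\pi_1A_i/\pi_1A_i^\circ$ inject into it \cite{O}. Let $B^\circ$ correspond to a torsion-free normal subgroup $Q'$ of finite index.

In the second case we may add an infinite cyclic subgroup to the malnormal collection and leave it unfilled. For deep enough $\dot A_i$ it injects into $Q$ by \cite{O}. So $Q$ is infinite and virtually special, and we may choose $Q'$ to surject onto $\bZ$. The resulting cyclic covers are as required.
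\end{proof}

\subsection{Cube complexes}
For a combinatorial immersion $Y\to X$ of compact cube complexes, let $|Y|$ be the number of vertices of $Y$. Let $\partial Y$ be the set of vertices of $Y$ at which some edge of $X$ fails to lift.

\begin{prop}\label{cube}
Let $X$ be a compact nonpositively curved cube complex with hyperbolic fundamental group. There is $K$ such that for every local isometry $Y\to X$ with $Y$ compact, some $d$-sheeted cover of $Y$ embeds in a finite cover $\hat X\to X$ with $|\hat X|\leq d\,(|Y|+K|\partial Y|)$.
\end{prop}

\begin{proof}
We may replace $Y$ by a cover of constant degree. We may also replace $X$ by a finite cover and $Y$ by its pullback. Implied constants below depend only on $X$.

Let the 1-skeleton of $\tilde X$ be $\delta$-hyperbolic, with $\delta\geq1$, and put $\rho=100\delta$. Convex subcomplexes more than $\rho$ apart have stabilizers that intersect trivially. Also, the convex hull of a $\kappa$-quasiconvex set of vertices lies within distance $D(\kappa,X)$ of that set \cite{H,SW}.

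By separability we may assume that the hyperplanes of $X$ are two-sided and are colored with $n$ colors, so that distinct hyperplanes of $\tilde X$ of the same color have carriers more than $\rho$ apart. This property passes to locally convex subcomplexes, with the same $\delta$. We induct on $n$, allowing $X$ to be disconnected. If $n=0$, then $X$ is a finite set and $Y$ is already a cover.

Let $\Sigma$ be the union of the hyperplanes of color $n$, and let $I=[-1,1]$. Then $X=X_1\cup(\Sigma\times I)$, where $X_1$ is the complement of the open carrier. The induction hypothesis applies to $\Sigma$ and to $X_1$. Let $P\times I\subset Y$ be the carrier of the hyperplanes of color $n$ in $Y$. The map $P\to\Sigma$ is a local isometry, and $|\partial P|\leq|\partial Y|$.

\medskip
{\bf I. Completing the hyperplanes.}
Thicken each component of $P$ by taking the convex hull of the $\rho$-neighborhood of its universal cover in $\tilde\Sigma$. This adds $O(|\partial Y|)$ vertices. Apply the induction hypothesis to the thickening. We obtain a finite cover $\Sigma'\to\Sigma$ containing a $d$-sheeted cover $P'$ of $P$, with $|\Sigma'|-|P'|=O(d|\partial Y|)$. Distinct lifts of components of $P'$ to the universal cover of a component of $\Sigma'$ are more than $\rho$ apart.

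Lemma \ref{command} now applies both to $P'\subset\Sigma'$ and to $P\times I\subset Y$. For each component of $P$, choose one regular cover that is deep enough for both applications. Pass to the resulting covers of $\Sigma'$ and $Y$, and take disjoint copies so that the two degrees over $P$ agree. The two preimages of $P$ are then isomorphic covers of $P$. After renaming, we have $P\subset\Sigma'$ with $|\Sigma'|-|P|=O(|\partial Y|)$. Set
\[
Z=Y\cup_{P\times I}(\Sigma'\times I).
\]
Both $|Z|-|Y|$ and $|\partial Z|$ are $O(|\partial Y|)$.

\medskip
{\bf II. Restoring convexity.}
The universal cover $\tilde Z$ of a component of $Z$ is a tree of spaces. Its vertex spaces are convex subcomplexes $\tilde Y$ and $\tilde\Sigma\times I$ of $\tilde X$. Its edge spaces $\tilde P\times I$ are more than $\rho$ apart. So a path of length at most $\rho$ lies in one vertex space or in two adjacent ones.

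Two adjacent vertex spaces meet in $\tilde X$ exactly in their edge space. Their union is isometrically embedded, because the median of a vertex of each and a vertex of the intersection lies in the intersection. Hence geodesics of $\tilde Z$ map to $\rho$-local geodesics. By \cite[III.H.1.13--14]{BH}, $\tilde Z$ embeds in $\tilde X$ with $3\delta$-quasiconvex image.

Taking convex hulls gives a local isometry $Z^c\to X$ with $Z\subset Z^c$. Every new vertex is within bounded distance of $\partial Z$. So $|Z^c|-|Y|$ and $|\partial Z^c|$ are $O(|\partial Y|)$.

\medskip
{\bf III. Completing the rest.}
Apply the induction hypothesis to the preimage $Z_1$ of $X_1$ in $Z^c$. A $d$-sheeted cover of $Z_1$ embeds in a finite cover $\hat X_1\to X_1$ with $O(d|\partial Y|)$ further vertices. The fibers of $Y$ over adjacent vertices of $X$ differ in size by at most $|\partial Y|$. So after adding $O(d|\partial Y|)$ copies of components of $X_1$, the degree of $\hat X_1$ is constant over each component of $X$.

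Apply Lemma \ref{command} to the components of the preimage of $\Sigma\times\{\pm1\}$ in $\hat X_1$. After passing to a cover, and enlarging $d$ by its degree, we may assume that for each component $\Sigma_i$ of $\Sigma$, all components over $\Sigma_i\times\{\pm1\}$ are copies of one regular cover $\Sigma_i^\circ$. There are equally many over the two sides.

Let $\Sigma'_j$ be a component of $\Sigma'$ over $\Sigma_i$. In the cover of $Z_1$, equally many copies of $\Sigma_i^\circ$ lie over $\Sigma_j'\times\{1\}$ and over $\Sigma_j'\times\{-1\}$. By regularity they are isomorphic as covers of $\Sigma_j'$. Join them in pairs by copies of $\Sigma_i^\circ\times I$, compatibly with the maps to $\Sigma_j'$. Join the remaining copies in pairs by any isomorphisms over $\Sigma_i$. The result is a cover $\hat X\to X$ with the same vertices as $\hat X_1$. It contains a $d$-sheeted cover of $Z$, hence one of $Y$.
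\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Choose $X$ as above with $\pi_1X=\Gamma$, and an equivariant quasi-isometry $q$ from the vertices of $\tilde X$ to $\bH^3$. Put $r=\diam M+1$. For a component $H\backslash\bH^3$ of $E$, let $\tilde C$ be the convex hull of the limit set and let $\tilde Y$ be the cubical convex hull of $q^{-1}(\cN_r\tilde C)$. The latter set is uniformly quasiconvex, so $q(\tilde Y)\subset\cN_{r'}\tilde C$ with $r'=r'(M)$. Let $Y$ be the disjoint union of the complexes $H\backslash\tilde Y$.

Every vertex of $\tilde Y$ lying over $\partial Y$ has a neighbor whose image lies outside $\cN_r\tilde C$. Counting Dirichlet domains for $\Gamma$ and using \eqref{collar} gives
\[
|\partial Y|=O(b(E)),\qquad\frac{|Y|}{|X|}\vol M\leq\vol C+O(b(E)).
\]
Let $M'$ be the cover of $M$ corresponding to the cover $\hat X$ of Proposition \ref{cube}. It has the required volume. If two translates of $\cN_1\tilde C$ meet, then the corresponding translates of $\tilde Y$ share a vertex. So the cover of $\cN_1C$ corresponding to the cover of $Y$ embeds in $M'$.
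\end{proof}

\section{Almost isometric finite covers}\label{s:ehr}

We first find handlebodies with small boundary.

\begin{lem}\label{schottky}
There are Schottky groups $F_n<G$ of rank two whose convex cores have volume tending to infinity, while $b(F_n\backslash\bH^3)$ stays bounded.
\end{lem}

\begin{proof}
The fiber group of the figure-eight knot complement is free of rank two, and its limit set is the whole sphere. By the density theorem \cite{NS,Oh}, it is an algebraic limit of Schottky groups $F_n$. Fix $o\in\bH^3$. Fixed points of loxodromic elements vary continuously, so the convex hull $\tilde C_n$ of the limit set of $F_n$ contains a ball about $o$ of radius $r_n\to\infty$.

The injectivity radius at $o$ is bounded below. The thin part of $F_n\backslash\bH^3$ consists of tubes, so the thick part is connected and unbounded. A path in it from $o$ to distance $r_n$ shows that the core has volume at least a constant times $r_n$.

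Join $o$ to its images under the generators and take the $F_n$-orbit of these segments. This connected graph accumulates on the whole limit set, and for large $n$ its 1-neighborhood lies in $\tilde C_n$. Suppose that, in some M\"obius coordinate, the annulus $e^{-m}<|z|<e^m$ lies in the domain of discontinuity and separates the limit set. Then $\tilde C_n$ meets the unit hemisphere in a set of diameter $O(e^{-m})$. The graph crosses this hemisphere, so $m$ is bounded.

The limit sets are therefore uniformly perfect, with a uniform constant. By \cite{BP}, the Thurston metric is at most a fixed multiple of the Poincar\'e metric, whose area is $4\pi$. So $b$ is bounded.
\end{proof}

We use Bowen's theorem \cite{B} in the following form. Let $\Delta$ be a cocompact lattice in a Lie group $\mathcal G$ with a left-invariant metric. Let $F<\mathcal G$ be a discrete free group of finite rank, and let $\tau>0$. Then there are a subgroup $F'<F$ of finite index and a map $\psi:F\to\mathcal G$ such that
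\[
\psi(F')\subset\Delta,\qquad\psi(g'g)=\psi(g')\psi(g),\qquad d(\psi(gs),\psi(g)s)\leq\tau
\]
for all $g'\in F'$, $g\in F$, and $s$ in a fixed symmetric free generating set.

\begin{lem}\label{block}
For every $\delta>0$ there are connected convex cocompact covers $E_1\to M$ and $E_2\to N$, a compact hyperbolic handlebody $D$, and orientation-preserving $(1+\delta)$-bilipschitz embeddings $\Phi_i:D\to E_i$ that are homotopy equivalences, such that
\[
\core E_i\subset\Phi_i(D)\subset\cN_1\core E_i,\qquad b(E_i)\leq\delta\vol\core E_i.
\]
\end{lem}

\begin{proof}
Fix a Schottky group $F$ for which $b$ is less than $\delta/2$ times the volume of the core, and let $\tilde C$ be its convex hull. Apply Bowen's theorem to the diagonal copy of $F$ in $G\times G$ and the lattice $\Gamma\times\Lambda$. Write $\psi=(\psi_1,\psi_2)$, and let $\tau\to0$.

Choose a smooth $F$-equivariant partition of unity $(\chi_g)_{g\in F}$ on $\cN_2\tilde C$ with compact supports. Let $\Phi_i(x)$ be the barycenter, in the hyperboloid model, of the points $\psi_i(g)g^{-1}x$ with weights $\chi_g(x)$. This map is equivariant for $\psi_i|_{F'}$. On every ball of fixed radius it is $o(1)$-close in $C^2$ to an element of $G$, uniformly in the ball.

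Hence $\Phi_i$ sends geodesics to curves of speed $1+o(1)$ and curvature $o(1)$, which stay $o(1)$-close to geodesics. So $\Phi_i$ is a $(1+o(1))$-bilipschitz embedding and $\psi_i(F')$ is convex cocompact. Every point of an ideal tetrahedron lies on a segment joining two opposite edges. The convex hull of the limit set of $\psi_i(F')$ is therefore within Hausdorff distance $o(1)$ of $\Phi_i(\tilde C)$.

Put $E_i=\psi_i(F')\backslash\bH^3$ and $D=F'\backslash\cN_{1/2}\tilde C$. After division by $[F:F']$, the numbers $\vol\core E_i$ and $b(E_i)$ converge to the corresponding numbers for $F$. So the lemma holds for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ehr}]
Take $\delta$ small in Lemma \ref{block}, and apply Theorem \ref{embed} to $E_1$ and $E_2$. We obtain finite covers $M'$ and $N'$ containing finite covers $U$ of $\Phi_1(D)$ and $U'$ of $\Phi_2(D)$. By \eqref{collar}, the $1/\eps$-neighborhoods of their complements have relative volume at most $K(M,N,\eps)\,\delta$. So $U$ and $U'$ are $\eps$-full. This remains true in a suitable component of each cover, and in all further covers.

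Distinct lifts to $\bH^3$ of components of $U$ are disjoint and contain the convex hulls of their stabilizers. These groups therefore form a malnormal collection, and the same holds for $U'$. Choose one regular cover $D^\circ\to D$ deep enough for Lemma \ref{command} on both sides. We may then assume that $U$ consists of $k$ copies of $D^\circ$, and $U'$ of $k'$ copies. By the last part of that lemma, pass to connected covers of $M'$ and $N'$ of degrees $k'$ and $k$ that are trivial over these copies. Now both sides contain $kk'$ copies. Lifts of $\Phi_2\Phi_1^{-1}$ give a $(1+\delta)^2$-bilipschitz homeomorphism between them.
\end{proof}

\section{Steering asymptotically Fuchsian surfaces}\label{s:caps}

\subsection{Background on good pants}
An $(\eps,R)$-\emph{good curve} is a conjugacy class in $\Gamma$ with complex length within $2\eps$ of $2R$. A \emph{good pair of pants} has its three complex half-lengths within $\eps$ of $R$. It has a \emph{foot} on each cuff $\gamma$. The foot is a point of the torus $N^1(\sqrt\gamma)$ of unit normal vectors modulo translation by the half-length. Let $\tau$ denote translation of this torus by $1+i\pi$. A gluing of two oriented pants along $\gamma$, with feet $x$ and $x'$, has \emph{error} $|x'-\tau x|$.

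A good element $g\in\Gamma$ is conjugate in $G$ to $u\mapsto e^{\ell}u$ with $|\ell-2R|<2\eps$. Put $g_t(u)=e^{t\ell}u$ for $t\in\bR$. A \emph{normal field} along $g$ is a $g_t$-orbit of unit normal vectors to its axis. Each foot lies in a unique normal field.

The following hold when $\eps$ is small and $R$ is large in terms of $\eps$ and $M$.

\begin{enumerate}
\item[(P1)] There is a closed oriented surface, possibly disconnected, made of good pants glued with errors less than $\eps/R$, whose feet are $\eps/R$-dense in $N^1(\sqrt\gamma)$ for every oriented good curve $\gamma$ \cite{KM,LM,KW}.

\item[(P2)] If a finite family of good curves is zero in $H_1(M;\bZ)$, then twice this family bounds an oriented surface made of good pants, with no control on the errors \cite[Theorem 1.4]{LM}.

\item[(P3)] Let $S$ be a closed connected surface made of good pants glued with errors less than $10\eps/R$. Its \emph{Fuchsian model} has the same pants graph, with all half-lengths $R$ and all errors zero. There is a quasiconformal map $\phi$ of the sphere conjugating the model to the representation $\pi_1S\to\Gamma$, with the following property. Choose a point on a lifted cuff, and an adjacent pair of pants. Normalize both pictures so that the cuff runs from $0$ to $\infty$, the point is at height one, and the normal field of these pants points there toward $1$. Then $\phi$ moves points by less than $1/100$ in the spherical metric.
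\end{enumerate}

Statement (P3) is the theorem of Kahn and Markovi\'c \cite{KM}, in the form proved by Kahn and Wright \cite[Theorem 2.2 and Appendix A]{KW}. They show that the natural map between the frames along the cuffs has arbitrarily small distortion up to any fixed distance, and that it induces a conjugacy with dilatation arbitrarily close to one. In the normalization above, this conjugacy is close to the identity on the real circle, and hence on the sphere.

\subsection{Caps}
Given a good element $g$ and a normal field, choose the coordinate $u$ so that the field points toward $1$ at height one. The \emph{wedge} $V\subset\bH^3\cup\bC^*$ is the union of the closed half-spaces over the discs $g_t\{|u-1|\leq1/2\}$, $t\in\bR$. Define $V^-\subset V\subset V^+$ in the same way, with radii $1/4$ and $3/4$. The ideal boundary of $V$ is a spiral sector. We call its two edges \emph{left} and \emph{right}, as seen when moving from $0$ to $\infty$.

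\begin{prop}\label{caps}
Let $\mathcal L$ be a finite family of good curves with normal fields, which is zero in $H_1(M;\bZ)$. Then $2\mathcal L$ bounds a compact oriented surface in $M$, each of whose components $\Sigma$ has nonempty boundary, is $\pi_1$-injective and convex cocompact, and has the following properties. To each boundary line $\beta$ of $\tilde\Sigma$ assign, equivariantly, the wedge $V_\beta$ of a field within $\eps$ of the given one.
\begin{enumerate}
\item The complements of the $V_\beta^-$ have pairwise disjoint closures in $\overline{\bH}{}^3$.
\item The part of the domain of discontinuity that lies in every $V_\beta$ is the disjoint union of two $\pi_1\Sigma$-invariant relatively closed sets. One contains all the left edges, and the other all the right edges.
\end{enumerate}
\end{prop}

\begin{proof}
Start from the surface given by (P2). We correct its gluings by iterating the surgery of \cite[Section 5]{AL}.

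Suppose pants $\pi$ and $\pi'$ meet along $\gamma$ with feet $x$ and $x'$. Choose points $x=x_0,\dots,x_m=\tau^{-1}x'$ in $N^1(\sqrt\gamma)$ with steps less than $\eps/R$. For each $j$, take a new copy $S_j$ of the surface in (P1). Cut it along a copy of $\gamma$ where pants $\pi_j$ and $\pi_j'$ meet and the foot of $\pi_j$ is within $\eps/R$ of $x_j$. Glue $\pi$ to $\pi_0'$, each $\pi_j$ to $\pi_{j+1}'$, and $\pi_m$ to $\pi'$. All these gluings have error less than $10\eps/R$.

At each boundary curve attach a chain of the same kind, with $x_m$ in the prescribed normal field, and leave the cuff of $\pi_m$ free. For the last surface $S_m$ use a finite cover, induced from a cover of its pants graph, whose pants graph has very large girth. Discard closed components. The resulting surface can be joined to its oppositely oriented copy by further chains, so (P3) applies to each of its components $\Sigma$.

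In the Fuchsian model, distinct boundary lines of $\tilde\Sigma$ are more than $20$ apart. To see this, note that an essential arc from a cuff to itself in a pair of pants has length at least $R-O(1)$. A geodesic arc of length at most $20$ leaving the boundary therefore follows a path without backtracking in the pants graph of $S_m$, of length bounded in terms of $R$. By the choice of girth it cannot return to the cut.

Let $\beta\neq\beta'$ be boundary lines. In the model, the plane bisecting their common perpendicular divides the sphere into closed discs $\Delta$ and $\Delta'$, on the sides of $\beta$ and $\beta'$. Normalize as in (P3) at the foot of the perpendicular on $\beta$. Then $\Delta'$ lies within $3e^{-10}$ of $1$, so $\phi(\Delta')$ lies in the interior of one of the discs defining $V_\beta^-$. Likewise $\phi(\Delta)$ lies in the interior of a disc defining $V_{\beta'}^-$. The interiors of these two discs cover the sphere, so their complementary closed half-spaces are disjoint. This proves (1).

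The model group preserves the real circle. The image of this circle under $\phi$ meets the domain of discontinuity in one arc for each $\beta$. In the normalization at $\beta$, that arc is the image of the negative real axis, so it misses $V_\beta$ by (P3). The set in (2) is therefore divided between the images of the upper and lower half-planes. By (P3) again, the left edge of $V_\beta$ lies in the first and the right edge in the second. As every $\beta$ is oriented as a boundary of $\tilde\Sigma$, the normalizations of the model differ by elements of $\PSL_2\bR$. So the upper half-plane is the same for all $\beta$.
\end{proof}

We call the cover $\pi_1\Sigma\backslash\bH^3$ of $M$ a \emph{cap}.

\section{Proof of Theorem \ref{extend}}\label{s:extend}

We enlarge $E$ by surgeries until $f$ can be made constant at infinity. Theorem \ref{embed} then finishes the proof.

\subsection{Surgery on covers}
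We cut $\bar E$ along the frontiers of two kinds of regions $V^-\subset V\subset V^+$. The first kind are wedges, taken modulo $g$. The second kind are the half-spaces over the discs $|z|\leq\eta/2$, $|z|\leq\eta$ and $|z|\leq2\eta$ in a M\"obius chart of $\partial E$. In both cases we call $V^+-V^-$ the \emph{collar} of the frontier of $V$.

Suppose finitely many collars are disjointly embedded in $\bar E$. A \emph{surgery} discards one side of each frontier and glues the frontiers in pairs. The gluing maps are elements of $\Gamma$ that match the collars and take retained sides to discarded sides.

The surgery has \emph{width} $w$ if every half-space that meets a frontier, and lies over a disc in $\Omega$ of Thurston diameter less than $w$, is contained in the collar. For wedges one can take $w$ to be an absolute constant. Indeed $\Omega\subset\bC^*$, so such a disc is small in the metric $|du|/|u|$. If its half-space meets $V$ then it lies in $V^+$, and if it meets $V^-$ then it lies in the interior of $V$. Likewise, for the second kind, $w$ is comparable to the Thurston length of the circle $|z|=\eta$.

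\begin{lem}\label{surgery}
A surgery of width $w$ on a convex cocompact cover $E$ produces a convex cocompact cover $E'$ of $M$ with
\[
\vol\cN_1\core E'\leq\vol\core E+K(w)\,b(E).
\]
The two Thurston metrics are $K(w)$-bilipschitz on the retained part of $\partial E$.
\end{lem}

\begin{proof}
The glued space is a compact manifold modeled on $\overline{\bH}{}^3$, with boundary modeled on the sphere. So its interior $E'$ is complete and convex cocompact. The gluing maps lie in $\Gamma$, so $E'$ has a local isometry to $M$, which is a covering.

Let $x$ be a retained point at distance $t>3$ from $\core E$. Take the half-space that is orthogonal to the normal ray through $x$, faces away from the core, and contains $x$ at depth two. It lies over a disc of Thurston diameter $O(e^{-t})$. If $t>r(w)$, it is contained in the retained part or in a collar. In either case it is also a half-space over a disc in the new domain of discontinuity, so $x\notin\cN_1\core E'$. Hence $\vol\cN_1\core E'\leq\vol\cN_{r(w)}\core E$, and \eqref{collar} gives the first claim.

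In the same way, round discs of definite Thurston size about retained boundary points survive. This bounds the new metric above. The lower bound holds because the fundamental group only grows, so the domain of discontinuity only shrinks.
\end{proof}

Put $J_\eta(z)=-\eta^2/z$. The action of $G$ on the compact space $\Gamma\backslash G$ is mixing. So for each $\eps_1>0$, all sufficiently small $\eta$, and all $k,k'\in G$, there are $h,h'$ within $\eps_1$ of the identity such that
\[
k'h'J_\eta(kh)^{-1}\in\Gamma.
\]
Thus any two charts of $\partial E$ can be perturbed by $\eps_1$ so that $J_\eta$ becomes a gluing map in $\Gamma$. Discarding the two half-spaces over $|z|\leq\eta$ and gluing by $J_\eta$ will be called \emph{adding a handle}. On the hemisphere, $J_\eta$ covers the reflection $z\mapsto-\bar z$ under vertical projection.

The surfaces $\partial E$ have uniformly bounded geometry. At a point of $\Omega$, take the round disc that realizes the Thurston metric to be the unit disc, centered at that point. We call this a \emph{normalized chart}. On $|z|\leq1/2$ the logarithm of the density of the metric is uniformly bounded and uniformly Lipschitz \cite{KP}. A smaller disc, of radius depending only on $M$, embeds in $\partial E$, because the nearest point retraction is 1-Lipschitz.

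So at any small fixed scale, $\partial E$ has a triangulation by circular arcs with edge lengths comparable to that scale and angles bounded below. It has $O(b(E))$ triangles. We use these triangulations for simplicial approximation of Lipschitz maps on $\partial E$.

\subsection{Closing up the map}
From here on, constants depend only on $M$, $T$ and $L$. Extend $f$ to $\bar E$ by the nearest point retraction, so that it is $L$-Lipschitz on $\partial E$.

An \emph{enlargement} is a convex cocompact cover $E'$, with a map $\bar E'\to T$, whose core contains $d\geq1$ disjoint copies of $C$ on which the map equals $f$, and which satisfies
\[
\vol\cN_1\core E'\leq d\,(\vol C+O(b(E))).
\]
This implies $b(E')=O(d\,b(E))$. We keep writing $f$ for the map. Each of the following operations takes enlargements to enlargements:
\begin{itemize}
\item taking any number of disjoint copies;
\item adding $O(d\,b(E))$ components from a finite list that does not depend on $E$;
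\item a surgery of width bounded below that retains the copies of $C$, provided the map is defined on the result.
\end{itemize}
We will perform a bounded number of these operations. All homotopies of $f$ will be supported away from the core. Note that a region $V$ of either kind retracts onto its ideal boundary by vertical projection. So we may arrange that $f|_V$ factors through that projection.

\medskip
{\bf I. Pushing the boundary into the 1-skeleton.}
Make $f$ simplicial on $\partial E$. The simplicial chain $f_*[\partial E]$ has norm $O(b(E))$, and it is a boundary in $T$. As $T$ is finite, it is a sum of $O(b(E))$ boundaries of oriented 3-simplices.

For each oriented 3-simplex $\Delta$ of $T$, fix a Schottky cover of $M$ with a simplicial map of degree one from its boundary to $\partial\Delta$. Extend the map over the handlebody with values in $\Delta$. After adding $O(b(E))$ such components, we have $f_*[\partial E]=0$ as a chain. The triangles on which $f$ is injective can now be paired, so that paired triangles have the same image $t$ with opposite orientations.

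Choose a chart of definite size inside each of these triangles. Add a handle between each pair, with fixed small $\eps_1$ and $\eta$. Before gluing, homotope $f$ on the two triangles, relative to their boundaries and with values in $t$, as follows. The discs $|z|\leq\eta$ map onto $t$ by bilipschitz maps that agree under $z\mapsto-\bar z$. The rest of each triangle maps to $\partial t$, with bounded Lipschitz constant. This is possible because the orientations are opposite.

The maps now agree on the glued hemispheres. By Lemma \ref{surgery}, we obtain an enlargement $E_1$ for which $f$ sends $\partial E_1$ to the 1-skeleton of $T$ with bounded Lipschitz constant.

\medskip
{\bf II. Removing the homology.}
Orient the edges of $T$, and make $f$ a simplicial map from $\partial E_1$ to the 1-skeleton. For each edge $a$, the preimage $c_a$ of its midpoint is a multicurve. We orient it so that the terminal vertex of $a$ is on its left.

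After rounding corners, these curves have bounded curvature in normalized charts, total length $O(b(E))$, and disjoint annular neighborhoods of width bounded below. We may assume that $f$ maps the neighborhood of $c_a$ to $a$, and everything outside the neighborhoods to vertices. Consider
\[
\theta=\sum_a[c_a]\otimes a\in H_1(M;\bQ)\otimes C_1(T;\bQ).
\]
It is integral, and its norm is $O(b(E))$. For a 1-cocycle $\omega$ of $T$, the cycle $\sum\omega(a)c_a$ is dual in $\partial E_1$ to $f^*\omega$. This class extends over $\bar E_1$, so the cycle bounds there. Hence $\theta\in H_1(M;\bQ)\otimes B_1(T;\bQ)$.

Curves $\gamma$ on the boundaries of finitely many Schottky covers span $H_1(M;\bQ)$. Given such a $\gamma$ and an oriented triangle $t$ of $T$, map the boundary of the cover to the circle $\partial t$ by a map dual to $\gamma$, and extend with values in $t$. Such components contribute $\pm[\gamma]\otimes\partial t$ to $\theta$, and these elements span the space containing $\theta$. So, after taking a bounded number of copies of $E_1$ and adding $O(b(E))$ such components, we may assume that
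\begin{equation}\label{null}
[c_a]=0\text{ in }H_1(M;\bZ)\quad\text{for every edge }a.
\end{equation}

\medskip
{\bf III. Making the curves good.}
Fix $\eps$ as in Section \ref{s:caps}. Then fix $\eps_1$ much smaller than $\eps$, and then $\eta<\eps_1$ so small that handles can be added and $R=3\log(1/\eta)$ is large enough for Section \ref{s:caps}.

Divide each component $c$ of each $c_a$ into $n_c\geq7$ arcs of equal length, between $\sigma$ and $2\sigma$. At each division point, rescale and rotate a normalized chart so that the point is $0$ and the next point is $1$. We choose the constant $\sigma$ much smaller than the width of the annular neighborhoods. We also make it so small that consecutive charts differ by $z\mapsto z-1$ up to an error $\eps_1$ in $G$.

For every $n\geq7$ there is a closed oriented triangulated surface whose vertices all have degree $n$. It is given by a torsion-free subgroup of finite index in the $(2,3,n)$ triangle group. Take enough copies of $E_1$ that, for every $c$, the copies of $c$ can be identified with the vertices of a union of such surfaces with $n=n_c$. Identify the division points on each copy, in cyclic order, with the half-edges at its vertex. For each edge, add a handle between the two corresponding charts. The width is comparable to $\eta\sigma$, which is a constant.

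The map $J_\eta$ preserves the upper half-plane and takes the negative real axis to the positive one. So an arc arriving at one end of a handle is continued by the arc leaving the other end, with left sides matching. The arcs close up into new curves, one for each triangular face, and each new curve consists of three arcs.

\begin{claim}
The new curves are $(\eps,R)$-good. Up to a small isotopy they are the cores of the ideal boundaries of wedges $V$, and the larger wedges $V^+$ are disjointly embedded in the new manifold.
\end{claim}

\begin{proof}
On each arc use the coordinate $u=z/(1-z)$, where $z$ is the chart at its initial point. Let $\mu(u)=\eta^2u$. Without the errors, the transition to the next arc would be $\nu_1\mu\nu_2$, where $\nu_1(u)=u/(1-u)$ and $\nu_2(u)=u+1$. Both $\mu\nu_2\mu^{-1}$ and $\mu^{-1}\nu_1\mu$ are within $O(\eta^2)$ of the identity. So each actual transition has the form $h\mu h'$, with $h$ and $h'$ within $O(\eps_1)$ of the identity. The constants here are absolute.

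These maps strongly contract the disc $|u|\leq1$ into itself, and their inverses do the same to $|u|\geq1$. So the holonomy $g\in\Gamma$ of a new curve has, in each of the three coordinates, fixed points within $O(\eps_1)$ of $0$ and $\infty$. Change the coordinates by $O(\eps_1)$ to put the fixed points at $0$ and $\infty$. The transitions become multiplications by $\eta^2(1+O(\eps_1))$. Hence $g$ has complex length $6\log(1/\eta)+O(\eps_1)$, and is good.

Take the normal field pointing to $u=1$ in the first coordinate. On the range $\eta/2\leq|u|\leq2/\eta$ of each coordinate, the ideal boundary of $V^+$ lies in $|\arg u|\leq50^\circ$, since $\arcsin(3/4)<49^\circ$. In the perturbed chart at either end of the arc, the nearby fixed point is $J_\eta$ of a point close to $\pm1$. So it is within $O(\eta^2)$ of the center of the discarded disc.

It follows that the part of the sector between the two discarded discs is a lens about the arc. Near each disc, this lens stays within $60^\circ$ of the direction of the arc. The two arcs at a disc point in opposite directions, so all the lenses are disjoint. They fit together across the handles into disjoint embedded annuli. Half-spaces over disjoint discs are disjoint, so the wedges $V^+$ are disjointly embedded too.
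\end{proof}

Before adding the handles, make $f$ equal to the midpoint of $a$ on the discs along $c_a$. Then $f$ descends, and we obtain an enlargement $E_2$. The old annular neighborhoods of $c_a$, joined by the handles, form a surface that maps to $a$. The new curves separate the left boundary of this surface from its right boundary. Since $a$ is an interval, after a homotopy $f$ maps each new wedge into its edge $a$ and maps the rest of $\partial E_2$ to vertices. Left edges of wedges go to terminal vertices, and right edges to initial vertices.

For each $a$ the new multicurve is obtained from the old one by oriented band sums, so \eqref{null} still holds. If $E_2$ contains $d$ copies of $C$, there are $O(d\,b(E))$ new curves.

\medskip
{\bf IV. Capping.}
There are finitely many good curves. Choose a finite $\eps$-dense set of normal fields along each. The families of good curves with these fields that vanish in $H_1(M;\bZ)$ form a finitely generated monoid, by Gordan's lemma. Apply Proposition \ref{caps} once to each generator. This gives a finite list of caps, independent of $E$.

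Take two copies of $E_2$. By \eqref{null}, for each $a$ the curves labeled $a$ bound a union of caps from the list. There are $O(d\,b(E))$ caps in all. Discard the wedges $V$ from $\bar E_2$, discard the complements of the same wedges from the caps, and glue along the frontiers. By the Claim and Proposition \ref{caps}(1), this is a surgery, and its width is an absolute constant.

It remains to define $f$ on the retained part of a cap attached to curves labeled $a$. It is already defined on the frontiers, with values in $a$. By Proposition \ref{caps}(2), we can extend it continuously to the ideal boundary by sending the left part to the terminal vertex and the right part to the initial vertex. By the Tietze theorem it then extends over the whole piece, with values in $a$.

We have built an enlargement $E_3$ for which $f(\partial E_3)$ consists of vertices. As $T$ is connected, we may assume it is a single vertex. Identify $\bar E_3$ with $\cN_1\core E_3$ by a homeomorphism fixing the core, and apply Theorem \ref{embed} to $E_3$. The lift of $f$ to the cover of $\cN_1\core E_3$ extends by a constant to all of $M'$. The volume bound follows from the definition of an enlargement. \qed

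\section{Maps of almost maximal degree}\label{s:dom}

\begin{proof}[Proof of Theorem \ref{dom}]
Fix geodesic triangulations of $M$ and $N$. Take $E_1$, $\Phi_1$ and $\Phi_2$ from Lemma \ref{block}, and let $\delta\to0$. The map $\Phi_2\Phi_1^{-1}$ gives an orientation-preserving, locally $(1+\delta)^2$-bilipschitz map $\core E_1\to N$. Apply Theorem \ref{extend} with $T=N$. Its constant does not depend on $\delta$. We obtain $f:M'\to N$, which lifts the given map on a cover $\hat C\subset M'$ of $\core E_1$.

Fix $r$ larger than $1/\eps$ and than the diameters of the simplices of $M$. By \eqref{collar}, the set $\cN_{3r}(M'-\hat C)$ has relative volume $O(\delta)$. Replace $M'$ by a component in which this is still true. In particular, $\hat C$ is $\eps$-full for small $\delta$.

Lift the triangulation of $M$ to $M'$. Then $\deg f\cdot\vol N$ is the sum of the signed volumes of the straightened images of the tetrahedra \cite{T}. If a tetrahedron is at distance more than $2r$ from $M'-\hat C$, a lift of $f$ is uniformly $o(1)$-close on it to an element of $G$. So its straightened image has signed volume $1+o(1)$ times its own volume. There are $O(\delta\vol M')$ other tetrahedra, and every geodesic tetrahedron has volume at most that of the regular ideal one. Therefore
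\[
\deg f\cdot\vol N=(1+o(1))\vol M'.\qedhere
\]
\end{proof}

\section{Equidistribution of the graphs}\label{s:equi}

\begin{proof}[Proof of Theorem \ref{equi}]
Let $x$ be a positive frame based at distance more than $1/\eps_n$ from the complement of $U_n$. By Arzel\`a--Ascoli, on any ball of fixed radius about $x$, a lift of $f_n$ is $o(1)$-close to an element of $G$, uniformly in $x$. Choose measurably a best such element on the unit ball, and let $F_n(x)\in\Lambda\backslash G$ be the image of the frame $x$ under it. For each fixed $g\in G$, the distance between $F_n(xg)$ and $F_n(x)g$ tends to zero uniformly wherever both are defined.

Let $\mu_n$ be the distribution in $\Gamma\backslash G\times\Lambda\backslash G$ of the pair formed by the projection of $x$ and $F_n(x)$. The frames considered make up a fraction at least $1-\eps_n$ of the frame bundle of the cover, whose volume is $G$-invariant. So every limit of the $\mu_n$ is invariant under the diagonal copy of $G$.

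The diagonal is generated by unipotent subgroups and is a maximal connected subgroup of $G\times G$. By Ratner's theorem \cite{R}, each ergodic component of a limit is either Haar measure or the measure on a diagonal orbit of finite volume. In the second case $\Gamma$ is commensurable with a conjugate of $\Lambda$, which we have excluded. So $\mu_n$ converges to Haar measure. Projecting to $M\times N$ gives the theorem.
\end{proof}

\end{document}
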